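\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{proposition*}{Proposition}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\wh}{\widehat}

\begin{document}

\title{Boolean functions with small spectral norm, without rounding}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

In this note we give a short proof, with a better bound, of the main theorem of Sanders \cite{San19}. It uses only the basic identities of Fourier analysis and the Cauchy--Schwarz inequality.

We begin with notation. Let $G:=\F_2^n$, with characters $\chi_r(x):=(-1)^{r\cdot x}$ for $r\in G$. The \textit{Fourier coefficients} and the \textit{spectral norm} of $f:G\to\R$ are
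\[
\wh f(r):=\E_{x\in G}f(x)\chi_r(x)\quad\text{and}\quad \|f\|_A:=\sum_r|\wh f(r)|.
\]
The indicator of a subspace has spectral norm $1$, so adding and subtracting a few such indicators produces an integer-valued function of small norm. The theorem says that every integer-valued function of small norm, and in particular every Boolean one, arises in this way.

\begin{theorem}\label{thm.main}
Let $f:G\to\Z$ have $\|f\|_A\le M$, where $M\ge 1$. Then, for some subspaces $V_1,\dots,V_L\le G$ and some choice of signs,
\[
f=\sum_{i=1}^L\pm1_{V_i}\quad\text{with}\quad L\le 2\cdot\lceil 9M^2\rceil!=\exp(O(M^2\log 2M)).
\]
\end{theorem}

The first bound independent of $n$ was $\exp(\exp(O(M^4)))$, due to Green and Sanders \cite{GS08}. Sanders \cite{San19} reduced it to $\exp(M^{3+o(1)})$ using the Balog--Szemer\'edi--Gowers theorem, almost-periodicity and a version of Freiman's theorem. For Boolean $f$, Shpilka, Tal and Volk \cite[Theorem 1.2]{STV14} gave an elementary proof of the dimension-dependent bound $\exp(O(M^2+M\log n))$.

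Additive combinatorics was recently removed from the dimension-free result by Carenini \cite{Car26}, building on work of Beke, Goh, Hatami, Jaffe and Naylor; see \cite[\S\S4--5]{BGHJN26} for a short account. That argument applies to all finite groups and gives $\exp(O(M^4))$ cosets. Like those of \cite{GS08,San19}, it splits $f$ into an average of its translates and a remainder. These pieces need not be integer-valued, so the induction runs over functions that are exponentially close to integer-valued, and the rounding error is tracked throughout. A second induction, originating in work of Goh and Hatami \cite{GH25}, is needed to find an average for which this error stays small.

We do not average, so every piece is exactly integer-valued and both the rounding and the second induction disappear. In exchange, our argument is specific to $\F_2^n$, and it does not yield the auxiliary statements about almost integer-valued functions that those proofs establish along the way.

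\section{Overview and conditional proof of the theorem}

As in \cite{GS08} we induct on the spectral norm. We lower it by two operations that preserve integrality: restriction $f\mapsto f1_H$, and differencing $f\mapsto f-\tau_tf$, where $\tau_tf(x):=f(x+t)$. Each of them loses information, but together they do not. If a set $W$ is the disjoint union of $H$ and $H+t$, then
\begin{equation}\label{eqn.key}
f1_W=f1_H+\tau_t(f1_H)+(f-\tau_tf)1_{H+t},
\end{equation}
because $\tau_t(f1_H)=(\tau_tf)1_{H+t}$. We shall arrange for all three terms on the right to have reduced norm.

We use three standard facts. First, $\|f\|_\infty\le\|f\|_A$ by Fourier inversion, so an integer-valued function of norm less than $1$ vanishes. Secondly, $\wh{\tau_tf}(r)=\chi_r(t)\wh f(r)$, so translation preserves the norm. Thirdly, if $W$ is a coset of $V\le G$, identified affinely with $\F_2^{\dim V}$, then
\begin{equation}\label{eqn.res}
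\|f1_W\|_A=\big\|f|_W\big\|_A\le\|f\|_A.
\end{equation}
To check this, translate so that $W=V$. The coefficient of $\chi_r|_V$ in $f|_V$ is $\sum_{s\in r+V^\perp}\wh f(s)$, which gives the inequality. It is also $|V^\perp|\wh{f1_V}(r)$, which gives the equality, since each character of $V$ comes from exactly $|V^\perp|$ values of $r$.

Given $M\ge1$, put
\[
\delta:=\frac1{16M},
\]
and call a function \textit{light} if it is integer-valued and has spectral norm at most $M-\delta$. The next two propositions, proved in \S\ref{sec.diff} and \S\ref{sec.hyp}, supply the $t$ and the $H$ for (\ref{eqn.key}).

\begin{proposition}\label{prop.diff}
Let $f:G\to\Z$ have $\|f\|_A\le M$, and let $V$ be the span of those $t\in G$ for which $f-\tau_tf$ is light. Then the support of $f$ meets at most $3M^2$ cosets of $V$.
\end{proposition}

\begin{proposition}\label{prop.hyp}
Let $f:G\to\Z$ have $0<\|f\|_A\le M$. Then either $f1_H$ is light for some affine hyperplane $H$, or $f-\sigma\chi_r$ is light for some $r\in G$ and $\sigma\in\{-1,1\}$.
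\end{proposition}

Together they give the inductive step. By a \textit{signed coset} we mean a function $\pm1_W$, where $W$ is a coset of a subspace of $G$.

\begin{lemma}\label{lem.it}
Let $f:G\to\Z$ have $\|f\|_A\le M$. Then $f$ is a sum of at most $9M^2$ functions, each of which is light or a signed coset.
\end{lemma}

\begin{proof}
Take $V$ from Proposition \ref{prop.diff}. It is enough to write $f1_W$ as a sum of at most three such functions for each coset $W$ of $V$ that meets the support of $f$. By (\ref{eqn.res}), Proposition \ref{prop.hyp} applies to $f|_W$, and a light function on $W$ remains light when extended by zero to $G$.

In the first case of that proposition, $f1_H$ is light for some coset $H\subset W$ of a subspace $U$ of codimension $1$ in $V$. The vectors $t$ with $f-\tau_tf$ light span $V$, so one of them lies in $V\setminus U$. For this $t$, the coset $W$ is the disjoint union of $H$ and $H+t$. The three terms on the right of (\ref{eqn.key}) are then light: the first by the choice of $H$, the second by translation invariance, and the third by the choice of $t$ and (\ref{eqn.res}).

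In the second case, $f|_W$ is a light function plus or minus a character of $W$. That character is either constant, or equal to $1$ and $-1$ on two complementary hyperplanes of $W$. Hence $f1_W$ is the sum of a light function and at most two signed cosets.
\end{proof}

Iterating gives the theorem for cosets.

\begin{theorem}\label{thm.cos}
Let $k\ge0$ be an integer and let $f:G\to\Z$ have $9\|f\|_A^2\le k$. Then $f$ is a sum of at most $k!$ signed cosets.
\end{theorem}

\begin{proof}
We induct on $k$. If $k\le8$ then $\|f\|_A<1$, so $f$ is the empty sum. Otherwise apply Lemma \ref{lem.it} with $M:=\sqrt k/3\ge1$ to split $f$ into at most $k$ pieces. Any light piece $g$ has
\[
9\|g\|_A^2\le9(M-\delta)^2=k-\frac98+\frac9{256M^2}\le k-1.
\]
Every piece is therefore a sum of at most $(k-1)!$ signed cosets, and the induction closes.
\end{proof}

Theorem \ref{thm.main} follows by taking $k=\lceil9M^2\rceil$, since for $x\notin V$ the set $V':=V\cup(x+V)$ is a subspace and $1_{x+V}=1_{V'}-1_V$.

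\section{Differences of small norm}\label{sec.diff}

Comparing a function with its translates is a classical approach to idempotent theorems, as in Amemiya and It\^o's proof \cite{AI64} of Cohen's theorem. The alternative between a norm decrement and a support lying in few cosets also appears in Carenini's argument \cite[\S4]{BGHJN26}, with the group of periods of the rounded function in place of our $V$. The calculation below is the standard one showing that if many vectors correlate with a fixed vector then two of them correlate with each other.

\begin{proposition*}[Proposition \ref{prop.diff}]
Let $f:G\to\Z$ have $\|f\|_A\le M$, and let $V$ be the span of those $t\in G$ for which $f-\tau_tf$ is light. Then the support of $f$ meets at most $3M^2$ cosets of $V$.
\end{proposition*}

\begin{proof}
Put $\phi(t):=\sum_r|\wh f(r)|\chi_r(t)$, so that $\phi(0)\le M$. Since $1-\chi_r(t)\ge0$,
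\[
\|f-\tau_tf\|_A=\sum_r|\wh f(r)|(1-\chi_r(t))\le M-\phi(t).
\]
If $t\notin V$ then the left side exceeds $M-\delta$, and so $\phi(t)<\delta$.

Let $x_1,\dots,x_K$ lie in distinct cosets of $V$ and satisfy $f(x_i)\ge1$. Fourier inversion and the Cauchy--Schwarz inequality give
\begin{align*}
K^2\le\Big(\sum_r\wh f(r)\sum_i\chi_r(x_i)\Big)^2
&\le M\sum_r|\wh f(r)|\Big(\sum_i\chi_r(x_i)\Big)^2\\
&=M\sum_{i,j}\phi(x_i+x_j)\le M(KM+K^2\delta).
\end{align*}
As $M\delta=\frac1{16}$, we get $K\le\frac{16}{15}M^2$. This bounds the number of cosets on which $f$ takes a positive value. The same bound holds for $-f$, which has the same $V$, and $\frac{32}{15}<3$.
\end{proof}

\section{Restrictions of small norm}\label{sec.hyp}

Restriction to a hyperplane merges Fourier coefficients in pairs, and cancellation within the pairs lowers the norm. We take this idea from Shpilka, Tal and Volk \cite[Lemma 3.1]{STV14}; it was found independently by Tsang, Wong, Xie and Zhang \cite{TWXZ13}. They treat $\pm1$-valued functions and obtain the cancellation from the identity $f^2=1$. For integer-valued functions we use the inequality $f^2\le f^4$ instead.

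\begin{proposition*}[Proposition \ref{prop.hyp}]
Let $f:G\to\Z$ have $0<\|f\|_A\le M$. Then either $f1_H$ is light for some affine hyperplane $H$, or $f-\sigma\chi_r$ is light for some $r\in G$ and $\sigma\in\{-1,1\}$.
\end{proposition*}

\begin{proof}
Write $a(s):=|\wh f(s)|$ and $\alpha:=\max_sa(s)$, and assume that the first alternative fails. For $r\ne0$, the hyperplanes $H_\pm:=\{x:\chi_r(x)=\pm1\}$ satisfy $\wh{f1_{H_\pm}}(s)=\frac12(\wh f(s)\pm\wh f(s+r))$. For real $u,v$ we have $\frac12|u+v|+\frac12|u-v|=|u|+|v|-\min\{|u|,|v|\}$, so
\[
2(M-\delta)<\|f1_{H_+}\|_A+\|f1_{H_-}\|_A=2\|f\|_A-\sum_s\min\{a(s),a(s+r)\}.
\]
Hence
\begin{equation}\label{eqn.overlap}
\sum_s\min\{a(s),a(s+r)\}<2\delta\quad\text{for all }r\ne0.
\end{equation}

Since $f$ is integer-valued, Parseval's identity and the Fourier expansion of $f^4$ give
\[
\sum_sa(s)^2=\E f^2\le\E f^4\le\sum_{s_1+s_2+s_3+s_4=0}a(s_1)a(s_2)a(s_3)a(s_4).
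\]
Consider a quadruple whose entries are not all equal. Start at an entry where $a$ is largest, and move round cyclically until the next entry is different. This shows that one of its four cyclic shifts has $a(s_1)=\max_ia(s_i)$ and $s_2\ne s_1$. For that shift the summand is at most $a(s_1)^2a(s_2)\min\{a(s_3),a(s_4)\}$. Separating the constant quadruples and applying (\ref{eqn.overlap}) with $r=s_1+s_2$, we obtain
\begin{align*}
\sum_sa(s)^2&\le\sum_sa(s)^4+4\sum_{s_1\ne s_2}a(s_1)^2a(s_2)\sum_{s_3}\min\{a(s_3),a(s_3+s_1+s_2)\}\\
&\le(\alpha^2+8M\delta)\sum_sa(s)^2.
\end{align*}
Now $f$ is not identically zero and $8M\delta=\frac12$, so $\alpha\ge1/\sqrt2>\frac23$.

Choose $r$ and $\sigma$ with $\wh f(r)=\sigma\alpha$. Subtracting $\sigma\chi_r$ from $f$ changes the modulus of this coefficient from $\alpha$ to $|\alpha-1|$ and leaves the others alone. The norm falls by $\min\{1,2\alpha-1\}>\frac13>\delta$, so the integer-valued function $f-\sigma\chi_r$ is light.
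\end{proof}

\end{document}
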